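\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{quest}{Question}[section]

\title[Sabitov polynomials in Lobachevsky spaces]{Sabitov polynomials and the Bellows Conjecture in Lobachevsky spaces of all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Sabitov ($n=3$) and Gaifullin ($n\ge4$), the volume of a simplicial polyhedron in $\R^n$ satisfies a monic equation whose coefficients are determined by the edge lengths. Hence flexible Euclidean polyhedra have constant volume. In Lobachevsky spaces this consequence has been established for bounded polyhedra in odd dimensions and for very small polyhedra. We obtain one monic equation that holds for all curvatures $\kappa\le0$ at once, in any dimension $n\ge3$. Its coefficients are analytic in the curvature and the squared edge lengths, its degree is singly exponential in the number of vertices, and at $\kappa=0$ it gives the Euclidean theorem. In particular, the Bellows Conjecture holds in all Lobachevsky spaces. We also prove the conjecture for polyhedra with ideal vertices, and for spherical polyhedra under a sharp bound on the total volume of the hinges.
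\end{abstract}

\maketitle

\section{Introduction}

In 1996 I.\,Kh.~Sabitov~\cite{Sab96} found an analogue of Heron's formula for simplicial polyhedra in $\R^3$. A second proof, based on places of fields, appeared in~\cite{CSW97}. A.\,A.~Gaifullin extended the result to $\R^4$ in~\cite{Gai11} and to all $\R^n$ in~\cite{Gai12}. We state it for the cycle polyhedra used in~\cite{Gai11}, which make sense in any space of constant non-positive curvature.

Throughout the paper $n\ge3$. For $\kappa\le0$, let $\X^n_\kappa$ be the oriented complete simply connected space of curvature $\kappa$. Thus $\X^n_0=\R^n$, and $\X^n_{-1}=\Lambda^n$ is the Lobachevsky space. Let $Z\ne0$ be an $(n-1)$-dimensional simplicial cycle with integer coefficients. Its \emph{support} $K=\supp(Z)$ is formed by the simplices occurring in $Z$ and their faces. Let $m$ and $r$ be the numbers of vertices and edges of $K$. Simplices of $K$ of dimensions $n-1$ and $n-2$ are called \emph{facets} and \emph{ridges}. The coefficient of an oriented simplex $\tau$ in a chain $C$ is written $C(\tau)$.

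\begin{defin}
A \emph{polyhedron} $P\colon Z\to\X^n_\kappa$ is an arbitrary assignment of points $P(v)\in\X^n_\kappa$ to the vertices of $K$. Its faces are the geodesic simplices spanned by these points; they may degenerate and intersect. Its \emph{generalized volume} is the sum of oriented volumes
$$
V_Z(P)=\sum_{\tau=[v_1\dots v_n]}Z(\tau)\,V\bigl([O\,P(v_1)\dots P(v_n)]\bigr)
$$
over the facets. It does not depend on the point $O$. We write $l(P)\in\R^r$ for the vector of squared edge lengths. A \emph{flex} is a continuous family $P_t$ with $l(P_t)$ constant.
\end{defin}

\begin{theorem}[Sabitov~\cite{Sab96}, Gaifullin~\cite{Gai11,Gai12}]\label{thm_known}
There is a polynomial $Q(V,l)$ with rational coefficients, monic in $V$, such that $Q(V_Z(P),l(P))=0$ for all $P\colon Z\to\R^n$.
\end{theorem}

The \emph{Bellows Conjecture} says that the volume does not change during a flex. Theorem~\ref{thm_known} proves it in $\R^n$. In spheres it is false~\cite{Ale97,Gai15a}. Gaifullin proved it for bounded polyhedra in $\Lambda^n$ with $n$ odd~\cite{Gai15b}, and for polyhedra in $\Lambda^n$ or $S^n$ whose edges are shorter than $2^{-m^2(n+4)}$~\cite{Gai17}. The cases of even $n$ and of polyhedra with ideal vertices are posed as open in~\cite{Gai15b}. The existence of a hyperbolic analogue of Theorem~\ref{thm_known} is listed as open in~\cite{AM}. The goal of this paper is to settle these three questions.

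Let $\omega_n$ be the volume of the unit sphere $S^n$. The square of the volume will be replaced by the entire function
$$
\Phi(\kappa,V)=\frac{\omega_n^2}{\pi^2\kappa^n}\sin^2\frac{\pi\kappa^{n/2}V}{\omega_n}
=V^2-\frac{\pi^2\kappa^n}{3\omega_n^2}\,V^4+\cdots .
$$
Let $\mathcal A_K\subset\R^{r+1}$ be the set of pairs $(\kappa,l)$ such that $\kappa\le0$ and each simplex of $K$, taken separately, has a possibly degenerate realization in $\X^n_\kappa$ with the squared edge lengths prescribed by $l$. Our main result is the following.

\begin{theorem}\label{thm_main}
Put $N=2^{(n+1)m}$. There are real analytic functions $a_1,\dots,a_N$ on a neighbourhood of $\mathcal A_K$ in $\R^{r+1}$ such that
\begin{equation}\label{eq_main}
W^N+a_1(\kappa,l)W^{N-1}+\dots+a_N(\kappa,l)=0
\end{equation}
for every $\kappa\le0$ and every polyhedron $P\colon Z\to\X^n_\kappa$, where $W=\Phi(\kappa,V_Z(P))$ and $l=l(P)$.
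\end{theorem}

\begin{remark}
Theorem~\ref{thm_main} contains Theorem~\ref{thm_known}. Put $\kappa=0$, dilate $P$ by a small factor $s$, and take the coefficient of $s^{2nN}$ in~\eqref{eq_main}. This replaces $a_j(0,l)$ by the part of degree $nj$ of its Taylor series at $l=0$. Now apply to the coefficients a $\Q$-linear map $\R\to\Q$ fixing $1$. We obtain a Sabitov polynomial of degree $2N$ in $V$. (The refinement with integer coefficients from~\cite{CSW97,Gai12} is not recovered.)

Exponential growth in $m$ is unavoidable. Indeed, $m-n$ simplices glued successively along facets can be folded so as to give any of the volumes $\pm V_1\pm\dots\pm V_{m-n}$. For convex polytopes in $\R^3$, degree bounds for relations of this kind were obtained by M.~Fedorchuk and I.~Pak~\cite{FP05}.
\end{remark}

The volumes of simplices in $\Lambda^n$ are uniformly bounded, and the level sets of the function $\Phi(-1,\cdot)$ are discrete. So Theorem~\ref{thm_main} implies the following.

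\begin{cor}\label{cor_bellows}
For every $n\ge3$, the polyhedra $P\colon Z\to\Lambda^n$ with given edge lengths have only finitely many different volumes. In particular, the Bellows Conjecture holds in $\Lambda^n$.
\end{cor}

The method also applies when some vertices are \emph{ideal}, that is, lie on the sphere at infinity. In this case we assume that the facets are non-degenerate. A flex is then a continuous family $P_t$ for which there are isometries of facets $P_0(\tau)\to P_t(\tau)$ that match the vertices and agree on common ridges. The agreement is automatic if $n\ge4$. If $n=3$, it forbids sliding along an edge with two ideal ends; otherwise every deformation of an ideal tetrahedron would be a flex.

\begin{theorem}\label{thm_ideal}
For every $n\ge3$, the volume of a polyhedron in $\Lambda^n$ with finite or ideal vertices is constant during any flex.
\end{theorem}

In the sphere the volume is defined modulo $\omega_n$. Call a ridge a \emph{hinge} of a flex if its dihedral angle is not constant.

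\begin{theorem}\label{thm_sphere}
Let $Z$ be the fundamental cycle of an oriented pseudomanifold, and let $P_t\colon Z\to S^n$ be a flex with non-degenerate facets. If the total $(n-2)$-volume of the hinges is less than $\omega_{n-2}$, then the volume of $P_t$ is constant.
\end{theorem}

\begin{remark}
The bound is sharp: take two triangulated $(n-1)$-dimensional hemispheres rotating about their common boundary. Since there are at most $m^{n-1}$ ridges, the hypothesis holds whenever all edges are shorter than $c_nm^{-(n-1)/(n-2)}$, where $c_n>0$ depends only on $n$. Compare the bound $2^{-m^2(n+4)}$ of~\cite{Gai17}.
\end{remark}

\section{Complex volume and Schl\"afli's formula}

We use the standard bilinear form $(\cdot,\cdot)$ on $\C^{k+1}$. The quadric $\Sigma^k=\{x:(x,x)=1\}$ deformation retracts onto $S^k$. It carries the closed holomorphic form $\mu_x(\xi_1,\dots,\xi_k)=\det(x,\xi_1,\dots,\xi_k)$, whose group of periods is $\omega_k\Z$. We identify $\Lambda^k$ with the set of points $(x_0,ix_1,\dots,ix_k)\in\Sigma^k$ with all $x_j$ real and $x_0>0$. On this set $\mu$ is $i^k$ times the volume form.

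Let $x=(x_v)$ be a collection of vectors indexed by vertices, and put $g_{uv}=(x_u,x_v)$. For an oriented simplex $\eta$, let $x_\eta$ be the ordered list of its vectors and let $D_\eta$ be their Gram determinant. Put $q_\eta(\lambda)=\sum_{u,v\in\eta}g_{uv}\lambda_u\lambda_v$, where $\lambda_v$ are the barycentric coordinates. If $\operatorname{Re}q_\eta>0$ on $\eta$, then
$$
P_x(\lambda)=q_\eta(\lambda)^{-1/2}\sum_v\lambda_vx_v
$$
maps $\eta$ to the quadric. For a $k$-simplex in $\Sigma^k$, direct substitution gives
\begin{equation}\label{eq_vol}
\int_{\eta}P_x^*\mu=\det(x_\eta)\int_\eta q_\eta^{-(k+1)/2}\,d\lambda .
\end{equation}

Let $\mathcal D\subset(\C^{n+1})^m$ be the open set where $\operatorname{Re}q_\tau>0$ on every facet $\tau$. For $x\in\mathcal D$, the cycle $P_x(Z)$ bounds a chain in $\Sigma^n$. The integral of $\mu$ over this chain is the \emph{complex volume} $\V(x)\in\C/\omega_n\Z$. For a polyhedron in $\Lambda^n$ it equals $i^nV_Z(P)$. For a ridge $\sigma$ we put
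$$
I_\sigma=\int_\sigma q_\sigma^{-(n-1)/2}\,d\lambda .
$$
This is a holomorphic function of the entries $g_{uv}$, $u,v\in\sigma$.

Next we define complex dihedral angles. Vectors $e,f$ form a \emph{hyperbolic pair} if $(e,e)=(f,f)=0$ and $(e,f)=1$. Suppose that the Gram determinants of all facets and ridges are nonzero. Orient every ridge $\sigma$ and choose $s_\sigma$ with $s_\sigma^2=-D_\sigma$. The plane orthogonal to $x_\sigma$ contains a hyperbolic pair $e_\sigma,f_\sigma$ with $\det(x_\sigma,e_\sigma,f_\sigma)=s_\sigma$, unique up to replacing it by $ce_\sigma,c^{-1}f_\sigma$. Write $\sigma w$ for the oriented facet obtained by appending a vertex $w$ to $\sigma$. Let
$$
y_{\sigma,w}=\alpha_we_\sigma+\beta_wf_\sigma
$$
be the projection of $x_w$ to this plane. Then $2\alpha_w\beta_w=D_{\sigma w}/D_\sigma\ne0$. We put
$$
\Theta_\sigma=\prod_w(\alpha_w/\beta_w)^{Z(\sigma w)} .
$$
Since $\partial Z=0$, we have $\sum_wZ(\sigma w)=0$. Hence $\Theta_\sigma$ does not depend on $c$. It is a nowhere vanishing regular function of $(x,s_\sigma)$, because
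$$
2\alpha_w\beta_{w'}=(y_{\sigma,w},y_{\sigma,w'})+\det(x_\sigma,y_{\sigma,w},y_{\sigma,w'})/s_\sigma .
$$
For a real pseudomanifold polyhedron, $\Theta_\sigma=\exp(\pm2i\theta_\sigma)$, where $\theta_\sigma$ is the dihedral angle.

The next lemma is the classical formula of Schl\"afli, cf.~\cite{Mil94,Gai15b}. We need it for complex cycles, so we include a proof.

\begin{lem}\label{lem_schl}
The function $\V$ is holomorphic on $\mathcal D$. Where the Gram determinants of all facets and ridges are nonzero, we have
\begin{equation}\label{eq_schl}
d\V=\frac{(-1)^n}{2(n-1)}\sum_\sigma s_\sigma I_\sigma\,d\log\Theta_\sigma .
\end{equation}
\end{lem}

\begin{proof}
The increment of $\V$ along a path is the integral of $\mu$ over the chain swept out by $P_x(Z)$. Therefore
$$
d\V=(-1)^{n-1}\sum_\tau Z(\tau)\sum_{v\in\tau}J_{\tau,v}\det(x_\tau,dx_v),\qquad
J_{\tau,v}=\int_\tau\lambda_vq_\tau^{-(n+1)/2}\,d\lambda .
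$$
In particular, $\V$ is holomorphic. Fix $w\in\tau$ and integrate $\partial e^{-q_\tau(\xi)}/\partial\xi_w$ over the positive orthant of $\R^n$. Substituting $\xi=a\lambda$ and integrating over $a>0$, we get
$$
(n-1)\sum_{v\in\tau}g_{wv}J_{\tau,v}=I_{\tau\setminus w}.
$$
Let $(g^{wv})$ be the inverse Gram matrix of $\tau=\sigma w$, and put $y=y_{\sigma,w}$. Then $\sum_vg^{wv}x_v=y/(y,y)$. Hence
$$
d\V=\frac{(-1)^{n-1}}{n-1}\sum_\sigma I_\sigma\sum_wZ(\sigma w)\,
\frac{\det(x_\sigma,y_{\sigma,w},dy_{\sigma,w})}{(y_{\sigma,w},y_{\sigma,w})} .
$$
Modulo the span of $x_\sigma$ we have $de_\sigma=\chi e_\sigma$ and $df_\sigma=-\chi f_\sigma$ for a $1$-form $\chi$. So the last fraction equals $-\frac12s_\sigma\bigl(d\log(\alpha_w/\beta_w)+2\chi\bigr)$. The terms with $\chi$ cancel, since $\sum_wZ(\sigma w)=0$.
\end{proof}

\section{Scheme of the proof}

A complex polyhedron can escape to infinity while its edge lengths converge. By~\eqref{eq_schl}, its volume may then have a logarithmic singularity. Our main task is to rule this out. The approach through complexification and Schl\"afli's formula is due to Gaifullin~\cite{Gai15b}. He showed that for odd $n$ the monodromy of the volume is both real and purely imaginary; as he notes, this gives nothing for even $n$. We compute the coefficient of the logarithm geometrically instead.

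Let $F$ be the field of germs of meromorphic functions at $t=0$. Let $\OO\subset F$ be the ring of holomorphic germs, and let $\ord$ be the order of vanishing.

\begin{defin}
A \emph{germ of polyhedra} consists of vectors $x_v\in F^{n+1}$ and elements $s_\sigma\in F$ such that
\begin{itemize}
\item $g_{uv}\in\OO$ whenever $u$ and $v$ lie in a common simplex of $K$;
\item the Gram determinants of all facets and ridges are nonzero elements of $F$, and $s_\sigma^2=-D_\sigma$.
\end{itemize}
The germ is \emph{hyperbolic} if, for every simplex of $K$, its matrix $(g_{uv}(0))$ is the Gram matrix of some points of $\Lambda^n$.
\end{defin}

\begin{lem}\label{lem_key}
For every hyperbolic germ, $\sum_\sigma s_\sigma(0)I_\sigma(0)\ord\Theta_\sigma=0$.
\end{lem}

This is the key lemma. We shall split the sum into oriented volumes of closed $(n-2)$-dimensional chains lying in $(n-2)$-dimensional Lobachevsky spaces. A precursor is the theorem of M.~Gallet, G.~Grasegger, J.~Legersk\'y, and J.~Schicho~\cite{GGLS}: a flexible polyhedron in $\R^3$ contains a cycle of edges whose signed lengths add up to zero.

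Now we introduce the curvature. On the smooth irreducible variety $M=\C^*\times(\Sigma^n)^m$, with points $(\kappa,x)$, put
$$
\ell_{uv}=2(1-g_{uv})/\kappa .
$$
Define $h\colon M\to\C^{r+1}$ by $h=(\kappa,\ell)$, where $\ell$ lists the $\ell_{uv}$ for the edges of $K$. Let $\Omega\subset\C^{r+1}$ be the open set where $\operatorname{Re}(1-\kappa\ell_{uv}/2)>0$ for all edges. Then
$$
W=\frac{\omega_n^2}{\pi^2\kappa^n}\sin^2\frac{\pi\V(x)}{\omega_n}
$$
is a single-valued holomorphic function on $h^{-1}(\Omega)$. Let $\mathcal B\subset\Omega\cap\R^{r+1}$ be the image of $\mathcal A_K$ under the entire map $(\kappa,l)\mapsto(\kappa,\ell)$ given by
\begin{equation}\label{eq_chord}
\ell_{uv}=2\bigl(1-\cos\sqrt{\kappa l_{uv}}\bigr)/\kappa .
\end{equation}

\begin{lem}\label{lem_small}
Let $(\kappa(t),x(t))$ be a point of $M$ with coordinates in $F$. Suppose that $\kappa\in t\OO$ and $\ell_{uv}\in\OO$ for all edges of $K$. Then $W$ is bounded as $t\to0$.
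\end{lem}

Lemmas~\ref{lem_key} and~\ref{lem_small} will be used to prove the first of the following two statements. We say that $W$ is \emph{bounded over} a point $a\in\Omega$ if it is bounded on the preimage under $h$ of some neighbourhood of $a$.

\begin{lem}\label{lem_bound}
The function $W$ is bounded over every point of $\mathcal B$.
\end{lem}

\begin{lem}\label{lem_int}
Let $U\subset\Omega$ be a Stein open set such that $W$ is bounded over every point of $U$. Then on $h^{-1}(U)$ the function $W$ satisfies a monic equation of degree $N$ whose coefficients are holomorphic functions on $U$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The points over which $W$ is bounded form an open set, which contains $\mathcal B$ by Lemma~\ref{lem_bound}. Every open subset of $\R^{r+1}$ has a basis of Stein neighbourhoods in $\C^{r+1}$~\cite{Gra58}. So Lemma~\ref{lem_int} applies to some $U\supset\mathcal B$. Compose the resulting coefficients with~\eqref{eq_chord}, and let $a_j(\kappa,l)$ be their real parts.

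Let $P$ be a polyhedron in $\X^n_\kappa$ with $\kappa<0$. Rescaling turns it into a polyhedron $x$ in $\Lambda^n$, and $h(\kappa,x)$ is the image of $(\kappa,l(P))$ under~\eqref{eq_chord}. We have $\V(x)=i^n|\kappa|^{n/2}V_Z(P)$. Hence $W(\kappa,x)=\Phi(\kappa,V_Z(P))$. This number is real, and~\eqref{eq_main} follows.

Finally, a polyhedron in $\R^n$ can be regarded as lying in the Klein model of $\X^n_\kappa$, a ball of radius $|\kappa|^{-1/2}$, for all small $\kappa<0$. Its edge lengths and volume tend to the Euclidean ones as $\kappa\to0$. So~\eqref{eq_main} holds for $\kappa=0$ by continuity.
\end{proof}

\section{Proof of Lemma~\ref{lem_key}}\label{sec_key}

Let $E$ be a vector space over $F$ with a non-degenerate symmetric bilinear form. By a \emph{lattice} we always mean a unimodular one: the $\OO$-span $L=\langle b_1,\dots,b_k\rangle$ of a basis whose Gram matrix lies in $\mathrm{GL}_k(\OO)$. We use three elementary facts.
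\begin{itemize}
\item A vector $y$ belongs to $L$ if and only if $(y,L)\subset\OO$.
\item If $L$ contains a lattice $L_0$ of a subspace $E_0$, then $L=L_0\oplus(L\cap E_0^\perp)$, and the second summand is a lattice of $E_0^\perp$.
\item A finitely generated submodule of $E$ on which the form takes values in $\OO$ has an orthogonal basis. Since the units of $\OO$ are squares, a lattice has an orthonormal basis.
\end{itemize}
It follows that a line has at most one lattice. A lattice of a plane is spanned by a hyperbolic pair $e,f$, and then all lattices of this plane are $\langle t^ke,t^{-k}f\rangle$, $k\in\Z$.

Join two lattices $L,L'$ by an edge if
\begin{equation}\label{eq_frame}
L=L_0\oplus\langle e,f\rangle,\qquad L'=L_0\oplus\langle te,t^{-1}f\rangle,
\end{equation}
where $e,f$ is a hyperbolic pair orthogonal to $L_0$. We call $e,f$ a \emph{frame} of the oriented edge $[LL']$. This is Kneser's neighbour relation; denote the resulting graph by $\G(E)$. In dimension $3$ it is the Bruhat--Tits tree of $\mathrm{SO}_3=\mathrm{PGL}_2$, cf.~\cite{Ser80}. We verify the properties that we need.

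\begin{lem}\label{lem_tree}
Suppose that $\dim E$ is $2$ or $3$ and $\G(E)\ne\emptyset$. Then $\G(E)$ is a tree. The path from $L$ to $L'$ has length $\dim_\C L/(L\cap L')$, and each lattice on it contains $L\cap L'$.
\end{lem}

\begin{proof}
For a plane this follows from the list of its lattices. Let $\dim E=3$, and put
$$
\delta(L,L')=-\min\{\ord(a,b):a\in L,\ b\in L'\}.
$$
Let $L\ne L'$, so that $k=\delta(L,L')>0$. Choose $a\in L$ and $b\in L'$ with $(a,b)=t^{-k}$. Then $\langle a,t^kb\rangle\subset L$ and $\langle t^ka,b\rangle\subset L'$ are lattices of the same plane. The orthogonal line has only one lattice. Therefore
$$
L=\langle e,g,f\rangle,\qquad L'=\langle t^ke,g,t^{-k}f\rangle,
$$
where $e,f$ is a hyperbolic pair and $g$ is a unit vector orthogonal to it. The lattices $L_j=\langle t^je,g,t^{-j}f\rangle$, $0\le j\le k$, form a path with the required properties.

We claim that $L_1$ is the only neighbour $L''$ of $L$ with $\delta(L'',L')\le k$. Write $L=\langle e',g',f'\rangle$ and $L''=\langle te',g',t^{-1}f'\rangle$ as in~\eqref{eq_frame}. Let $f'=\alpha e+\gamma g+\beta f$, so that $2\alpha\beta+\gamma^2=0$. If $\alpha$ is a unit, then $\ord(t^{-1}f',t^{-k}f)=-k-1$, whence $\delta(L'',L')>k$. Otherwise $t$ divides $\gamma$, so $\beta$ is a unit and $t^2$ divides $\alpha$. Thus $t^{-1}f'\in L_1$. From $(g',f')=0$ we get $(g',f)\in t\OO$, so $g'\in L_1$. Also $te'\in tL\subset L_1$. Hence $L''\subset L_1$, and so $L''=L_1$.

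Suppose that the graph contains a simple cycle. Take $L'$ on it, and take $L$ on it with $\delta(L,L')$ maximal. The two neighbours of $L$ in the cycle contradict the claim.
\end{proof}

Let $\G=\G(F^{n+1})$, and orient its edges arbitrarily. To an edge $\eps=[LL']$ we assign the complex vector space
$$
R_\eps=(L\cap L')/t(L+L').
$$
In the notation~\eqref{eq_frame} we have $L\cap L'=L_0\oplus\langle te,f\rangle$ and $R_\eps\cong L_0/tL_0$. So $\dim R_\eps=n-1$. Denote the class of $y\in L\cap L'$ by $\bar y$. The formulas
$$
(\bar y,\bar y')=(y,y')|_{t=0},\qquad
\det\nolimits_\eps(\bar y_1,\dots,\bar y_{n-1})=\det(y_1,\dots,y_{n-1},e,f)|_{t=0}
$$
define a non-degenerate bilinear form and a nonzero alternating form on $R_\eps$.

The form $\det_\eps$ does not depend on the frame. Indeed, another frame satisfies $e'\in ae+L\cap L'$ and $f'\in bf+t(L\cap L')$ with $a,b\in\OO$. The equality $(e',f')=1$ gives $a(0)b(0)=1$. It remains to note that the determinant of any $n+1$ vectors of $L\cap L'$ lies in $t\OO$.

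Now take any germ of polyhedra. Call a simplex $\eta$ of $K$ \emph{regular} if $D_\eta(0)\ne0$. Call a ridge \emph{thick} if it is regular or has a regular $(n-3)$-dimensional face.

\begin{lem}\label{lem_chains}
There are integer $(n-2)$-chains $C_\eps$ in $K$, indexed by the edges of $\G$ and almost all zero, and vectors $\bar x_v\in R_\eps$ for the vertices $v$ of $\supp(C_\eps)$, with the following properties.
\begin{enumerate}
\item[(a)] Each ridge occurring in $C_\eps$ is thick, and its vectors $\bar x_v$ have Gram matrix $(g_{uv}(0))$.
\item[(b)] No regular simplex occurs in $\partial C_\eps$.
\item[(c)] For every ridge, $s_\sigma(0)\ord\Theta_\sigma=\sum_\eps C_\eps(\sigma)\det_\eps(\bar x_\sigma)$.
\item[(d)] If $Z$ is the fundamental cycle of a pseudomanifold and $\sigma$ is regular, then $|C_\eps(\sigma)|\le\min(1,|\ord\Theta_\sigma|)$.
\end{enumerate}
\end{lem}

\begin{proof}
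Substitute $t^2$ for $t$. This doubles all orders and turns every element of the original field into a square. The module spanned by the vertices of a facet $\tau$ has an orthogonal basis, and we can now normalize it. Adding a unit normal $\nu_\tau$ to the facet, we obtain a lattice $L_\tau$ that contains $\nu_\tau$ and all $x_v$, $v\in\tau$.

For a simplex $\eta$, let $\G_\eta\subset\G$ be the full subgraph on the lattices containing all $x_v$, $v\in\eta$. If $\eta$ is regular, these lattices are the direct sums of $\langle x_\eta\rangle$ with the lattices of the orthogonal complement. By Lemma~\ref{lem_tree}, $\G_\eta$ is a tree for regular $\eta$ of dimension $n-2$ or $n-3$. If a ridge $\sigma$ has a regular $(n-3)$-face $\rho$, then $\G_\sigma$ is a subtree of $\G_\rho$ by the last assertion of that lemma.

So for every oriented thick ridge $\sigma$ there is a unique $1$-chain $c_\sigma$ in $\G_\sigma$ with
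$$
\partial c_\sigma=\sum_wZ(\sigma w)\,[L_{\sigma w}].
$$
Put $c_\sigma=0$ for the other ridges, and define $C_\eps(\sigma)=c_\sigma(\eps)$. If this coefficient is nonzero and $\eps=[LL']$, then the vertices $x_v$ of $\sigma$ lie in $L\cap L'$. Let $\bar x_v$ be their classes in $R_\eps$. Then (a) holds.

Let $\rho$ be a regular oriented $(n-3)$-simplex. All ridges $\rho u$ are thick, and
\begin{equation}\label{eq_cycle}
\partial\sum_uc_{\rho u}=\sum_{u,w}Z(\rho uw)\,[L_{\rho uw}]=0,
\end{equation}
because $Z(\rho uw)=-Z(\rho wu)$. Thus $\sum_uc_{\rho u}$ is a $1$-cycle in the tree $\G_\rho$, so it is zero. Its coefficient at $\eps$ is $\pm(\partial C_\eps)(\rho)$. This proves (b).

If $\sigma$ is not regular, both sides of (c) vanish. Let $\sigma$ be regular. Then $\G_\sigma$ is the line with vertices
$$
L^{(k)}=\langle x_\sigma\rangle\oplus\langle t^ke_\sigma,t^{-k}f_\sigma\rangle,\qquad k\in\Z .
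$$
Let $L_{\sigma w}=L^{(k_w)}$. We have $\nu_{\sigma w}=a(\alpha_we_\sigma-\beta_wf_\sigma)$ with $-2a^2\alpha_w\beta_w=1$. This vector lies in $L^{(k_w)}$, so $\ord(a\alpha_w)\ge k_w$ and $\ord(a\beta_w)\ge-k_w$. The two orders add up to zero. Hence $2k_w=\ord(\alpha_w/\beta_w)$.

Consequently, the order of $\Theta_\sigma$ in the original parameter is
$$
\sum_wZ(\sigma w)k_w=\sum_kc_\sigma\bigl([L^{(k)}L^{(k+1)}]\bigr).
$$
If $\eps=[L^{(k)}L^{(k+1)}]$, the frame $t^ke_\sigma,t^{-k}f_\sigma$ gives $\det_\eps(\bar x_\sigma)=s_\sigma(0)$. Reversing $\eps$ changes the signs of both $\det_\eps$ and $C_\eps$. This proves (c). In the situation of (d), the chain $c_\sigma$ is a simple path of length $|\ord\Theta_\sigma|$, and (d) follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_key}]
By (c), it suffices to show for each $\eps$ that
\begin{equation}\label{eq_flat}
\sum_\sigma C_\eps(\sigma)\det\nolimits_\eps(\bar x_\sigma)\,I_\sigma(0)=0 .
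\end{equation}
Since the germ is hyperbolic, a simplex is regular exactly when its realization in $\Lambda^n$ is non-degenerate. Hence every thick ridge has a regular $(n-3)$-face.

Let $\rho$ be a regular $(n-3)$-simplex of $\supp(C_\eps)$. The real span of $\bar x_\rho$ has signature $(1,n-3)$. Its orthogonal complement in $R_\eps$ is a line $\C\nu$ with $(\nu,\nu)=-1$. Adding $\R\nu$ to the span, we get the unique real subspace containing $\bar x_\rho$ on which the form is real of signature $(1,n-2)$. Let $H_\rho\cong\Lambda^{n-2}$ be the sheet of the unit hyperboloid of this subspace that contains the points $\bar x_\rho$.

Suppose that $\sigma=\rho u$ occurs in $C_\eps$. The Gram matrix of $\bar x_\sigma$ is that of points of $\Lambda^n$. So the projection of $\bar x_u$ to the span of $\bar x_\rho$ has real coefficients. The remaining component has real non-positive square, and hence lies in $\R\nu$. The products of $\bar x_u$ with the vertices of $\rho$ are positive. Therefore $\bar x_u\in H_\rho$. By uniqueness, $H_\rho$ is the same for all regular $(n-3)$-faces $\rho$ of $\sigma$. Denote it by $H_\sigma$.

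Write $C_\eps=\sum_HC_H$, where $C_H$ collects the ridges with $H_\sigma=H$. All ridges of $C_\eps$ containing a given regular $(n-3)$-simplex fall into the same summand. So, by (b), $C_H$ is a chain of geodesic simplices in $H$ whose boundary consists of degenerate simplices. The oriented volume of such a chain equals that of the cone over its boundary from a point of $H$, which is zero. By~\eqref{eq_vol}, the contribution of $C_H$ to~\eqref{eq_flat} is a constant multiple of this oriented volume.
\end{proof}

\section{Proof of Lemma~\ref{lem_small}}

The next statement is a homological variant of Gaifullin's Main Lemma in~\cite{Gai12}; see also~\cite{Gai17}. The choice of extremal pairs in its proof comes from there, as does the way we apply it.

\begin{lem}\label{lem_clique}
Let $(\ell_{uv})$ be a finite symmetric matrix over $F$ with zero diagonal and of rank less than $2n$. Let $\widetilde K$ be the complex whose simplices are the sets of indices on which all $\ell_{uv}$ lie in $\OO$. Then $H_{n-1}(\widetilde K;\Z)=0$.
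\end{lem}

\begin{proof}
We identify a set $S$ of vertices with the full subcomplex of $\widetilde K$ on it. Suppose that $k\ge0$ and that $S$ is minimal with $\widetilde H_k(S)\ne0$. Then $S$ is not a simplex. By the Mayer--Vietoris sequence, the link in $S$ of any vertex $v$ has $\widetilde H_{k-1}\ne0$. This link is the full subcomplex on the neighbours of $v$ in $S$.

Assume that $H_{n-1}(\widetilde K)\ne0$. Then we can choose successively sets $S_1\supset\dots\supset S_n$ and vertices $u_j,v_j\in S_j$ so that
\begin{itemize}
\item $S_j$ is minimal with $\widetilde H_{n-j}(S_j)\ne0$;
\item $d_j=\ell_{u_jv_j}$ has the least order among the $\ell_{uv}$ with $u,v\in S_j$, so that $\ord d_j<0$;
\item $S_{j+1}$ consists of neighbours of $v_j$.
\end{itemize}
Take the rows and columns $v_1,\dots,v_n,u_1,\dots,u_n$ of the matrix, and divide the row and the column $u_j$ by $d_j$. All entries now lie in $\OO$. The entries in the positions $(u_j,u_k)$, and in the positions $(v_j,u_k)$ with $j<k$, lie in $t\OO$. Those in the positions $(v_j,u_j)$ equal $1$. So the determinant equals $\pm1$ at $t=0$, which contradicts the bound on the rank.
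\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_small}]
The matrix $\ell_{uv}=2(1-g_{uv})/\kappa$, taken over all pairs of vertices, has rank at most $n+2<2n$. We have $K\subset\widetilde K$. By Lemma~\ref{lem_clique}, $Z=\partial Y$ for a chain $Y$ in $\widetilde K$. On the simplices of $\widetilde K$ all $g_{uv}$ tend to $1$. So for small $t\ne0$ the map $P_x$ is defined on $\widetilde K$, and~\eqref{eq_vol} gives
$$
\V=\sum_\eta Y(\eta)\det(x_\eta)\int_\eta q_\eta^{-(n+1)/2}\,d\lambda\pmod{\omega_n\Z}.
$$
The integrals are bounded. Subtracting one row of the Gram matrix from the others, we see that $\det(x_\eta)^2=D_\eta\in\kappa^n\OO$. Thus the sum is $O(|\kappa|^{n/2})$, and $W$ is bounded.
\end{proof}

\section{Proof of Lemmas~\ref{lem_bound} and~\ref{lem_int}}

We use Hironaka's theorem~\cite{Hir64} in the following form. A morphism from a smooth affine variety $X$ to $\C^{r+1}$ extends to a proper morphism from a smooth variety $\overline X$, in which $X$ is the complement of a divisor with normal crossings.

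\begin{proof}[Proof of Lemma~\ref{lem_bound}]
Take the dense Zariski open subset of $M$ where the Gram determinants of all facets and ridges are nonzero. Let $X$ be its finite unramified cover obtained by adjoining all $s_\sigma$. Extend $h$ to a proper morphism $\bar h\colon\overline X\to\C^{r+1}$ as above. By properness, it suffices to show that $W$ extends holomorphically to every point $p\in\overline X$ with $\bar h(p)\in\mathcal B$.

Choose a coordinate polydisc $B$ centred at $p$ such that $\bar h(B)\subset\Omega$ and $B\setminus X=\{z_1\cdots z_k=0\}$. The functions $g_{uv}$ for the edges of $K$ are holomorphic on $B$. Hence so are the $I_\sigma$, and so are the locally bounded functions $s_\sigma$. Each $\Theta_\sigma$ is a Laurent monomial in $z_1,\dots,z_k$ times an invertible holomorphic function. By~\eqref{eq_schl},
$$
d\V=\sum_{j=1}^k\varphi_j\,\frac{dz_j}{z_j}+\psi,
$$
where the functions $\varphi_j$ and the form $\psi$ are holomorphic on $B$. The period of $d\V$ around $z_j=0$ is $2\pi i\varphi_j|_{z_j=0}$. Since $d\V$ is closed, $\varphi_j|_{z_j=0}$ is a constant $c_j$.

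Take positive integers $b_1,\dots,b_k$, and consider the curve given by $z_j=t^{b_j}$ for $j\le k$ and $z_j=0$ for $j>k$. It defines a germ of polyhedra. This germ is hyperbolic because $\bar h(p)\in\mathcal B$. (If $\kappa(p)=0$, the limiting Gram matrices consist of ones and are realized by coinciding points.) The residue of $d\V$ on the curve is $\sum b_jc_j$. It vanishes by~\eqref{eq_schl} and Lemma~\ref{lem_key}. As the $b_j$ are arbitrary, all $c_j$ are zero. So $d\V$ extends to a closed holomorphic form on $B$, and $\V$ has a holomorphic branch on $B$.

Thus $\kappa^nW$ is holomorphic on $B$. Suppose that $W$ is not. Then there is a point $p'\in B$ that lies on the polar divisor of $W$ and not on its zero divisor. We have $\kappa(p')=0$, and $|W|\to\infty$ at $p'$. A line through $p'$ not contained in $B\setminus X$ contradicts Lemma~\ref{lem_small}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_int}]
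Extend $h$ to a proper morphism $\bar h\colon\overline M\to\C^{r+1}$. By Riemann's extension theorem, $W$ is holomorphic on $\bar h^{-1}(U)$.

Let $Y=\bar h(\overline M)$ and $d=\dim Y$. The map $h$ is invariant under rotations, so $d\le\dim M-1=nm$. By Noether normalization, there is a linear map $\pi\colon\C^{r+1}\to\C^d$ that is finite and surjective on $Y$. Then $\psi=\pi\bar h$ is proper and surjective.

A fibre of $\pi h$ is the part $\kappa\ne0$ of a set given by $m+d$ equations of degree at most $2$ in $(\kappa,x)$. Namely, these are the equations $(x_v,x_v)=1$ and the $d$ linear equations in $(\kappa,\ell)$ multiplied by $\kappa$. By B\'ezout's inequality, the fibre has at most $2^{m+d}\le N$ irreducible components. Over a nonempty Zariski open set $T\subset\C^d$, the map $\psi$ is a submersion and every component of every fibre meets $M$. So over $T$ it is a smooth fibre bundle whose fibres are compact complex manifolds with at most $N$ components.

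We first find an equation near a point $a\in U\cap Y$. Choose a ball $U'\subset U$ centred at $a$ whose boundary misses the finite set $Y\cap\pi^{-1}(\pi(a))$. Then choose a ball $B$ centred at $\pi(a)$ that misses $\pi(Y\cap\partial U')$, and put $U_a=U'\cap\pi^{-1}(B)$. The set $\bar h^{-1}(U_a)$ is open and closed in $\psi^{-1}(B)$.

For $b\in B\cap T$, the function $W$ is constant on each component of $\psi^{-1}(b)$ lying in $\bar h^{-1}(U_a)$. Let $W_1(b),\dots,W_k(b)$ be these constants. Here $k\le N$, and $k$ does not depend on $b$ because $B\cap T$ is connected. Local sections of $\psi$ show that the $W_j$ are locally holomorphic. By properness, their elementary symmetric functions are bounded near every point of $B$, so they extend holomorphically to $B$. This gives a monic equation of degree $k$ for $W$ over $U_a$. Multiplying it by $W^{N-k}$, we make the degree equal to $N$.

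Finally, the sheaf $\bar h_*\OO_{\overline M}$ is coherent by Grauert's direct image theorem~\cite{GR84}. Consider the map of sheaves on $U$
$$
\OO_U^N\to\bar h_*\OO_{\overline M},\qquad(a_1,\dots,a_N)\mapsto\sum_ja_jW^{N-j}.
$$
We have shown that $-W^N$ is a section of its image. Its kernel is coherent, so it has zero first cohomology on $U$ by Cartan's Theorem~B. Hence $-W^N$ is the image of a global section.
\end{proof}

\section{Proof of Theorems~\ref{thm_ideal} and~\ref{thm_sphere}}

We first arrange that the Gram matrices of the facets are constant. In the sphere this is so already. In $\Lambda^n$, represent the ideal vertices of $P_0$ by isotropic vectors with $x_0>0$. The isometry $P_0(\tau)\to P_t(\tau)$ is unique, depends continuously on $t$, and extends linearly. We use it to transport the vectors. Two facets with a common ridge give the same vectors at the vertices of this ridge. The facets at a vertex $v$ fall into classes connected through ridges containing $v$, and we replace $v$ by one copy for each class. This preserves the condition $\partial Z=0$ and the volume, and the vectors $x_v$ are now well defined.

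In both theorems the numbers $D_\sigma$ are constant and have the same sign. So we can take $s_\sigma=\zeta\sqrt{|D_\sigma|}$ with one $\zeta\in\{1,i\}$. Let $V_\sigma$ be the volume of the ridge $\sigma$. If $n=3$, we cut each edge at the horospheres $(x_v,\cdot)=1/\sqrt2$ about its ideal ends, and let $V_\sigma$ be the signed length of the remaining segment. Along any analytic arc of real polyhedra with the given Gram matrices,
\begin{equation}\label{eq_real}
d\V=\frac{(-1)^n\zeta}{2(n-1)}\,\theta,\qquad\theta=\sum_\sigma V_\sigma\,d\log\Theta_\sigma .
\end{equation}
Without ideal vertices, this follows from~\eqref{eq_vol} and~\eqref{eq_schl}.

With ideal vertices it is the usual extension of Schl\"afli's formula, cf.~\cite{Mil94}. To obtain it, apply~\eqref{eq_schl} to the vectors $x_v+(\delta,0,\dots,0)$, integrate over a compact subarc, and let $\delta\to+0$. The integrals~\eqref{eq_vol} converge monotonically, which suffices for $n\ge4$. For $n=3$ the perturbed edge lengths are $V_{uv}+b_u+b_v+o(1)$, where $b_v=0$ for finite $v$ and $b_v=O(|\log\delta|)$ for ideal $v$. In the latter case the coefficient of $b_v$ is $O(\delta)$. Indeed, at $\delta=0$ it is proportional to the differential of the angle sum of the closed Euclidean polygons cut out on the horosphere, and so it vanishes.

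\begin{lem}\label{lem_flex}
Suppose that $\sum_\sigma V_\sigma\ord\Theta_\sigma=0$ for every germ of polyhedra that has the given constant Gram matrices, and in which $\Theta_\sigma$ is constant whenever it is constant during the flex. Then the volume is constant during the flex.
\end{lem}

\begin{proof}
We use the argument of Liouville type from~\cite{Gai15b}. The real polyhedra with the given Gram matrices and the given constant values $\Theta_\sigma$ form a semialgebraic set, on which the volume is continuous. Two points of a connected component of this set can be joined by a semialgebraic path, which is analytic outside finitely many points. So it is enough to consider one analytic semialgebraic arc. It lies on an irreducible complex algebraic curve. Let $\Gamma$ be the compact Riemann surface of this curve.

Every point of $\Gamma$ defines a germ as in the hypothesis. Hence $\theta$, which has at most simple poles, is holomorphic on $\Gamma$. Since the $V_\sigma$ are real, $\sum V_\sigma\log|\Theta_\sigma|$ is a harmonic function on $\Gamma$ with differential $\operatorname{Re}\theta$. This function is constant. Thus $\theta=0$, and~\eqref{eq_real} completes the proof.
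\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_sphere}]
Apply Lemma~\ref{lem_chains} to a germ as in Lemma~\ref{lem_flex}. All simplices are regular, so $C_\eps$ is a cycle. By (d), it consists of hinges with coefficients $\pm1$. In an orthonormal basis of $R_\eps$ we have $\det_\eps=\pm i\det$. By~\eqref{eq_vol}, the left-hand side of~\eqref{eq_flat} is $\pm i$ times the integral of $\mu$ over the cycle $P_{\bar x}(C_\eps)$ in $\Sigma^{n-2}$. So it lies in $i\omega_{n-2}\Z$. Its absolute value is at most the total volume of the hinges, so it is zero. Now use (c) and Lemma~\ref{lem_flex}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_ideal}]
Again apply Lemma~\ref{lem_chains} to a germ as in Lemma~\ref{lem_flex}. All simplices of positive dimension are regular. If $n\ge4$, this includes all $(n-3)$-simplices, and the integrals $I_\sigma$ are finite. The proof of~\eqref{eq_flat} then applies as written, with some vertices being ideal points of the spaces $H$.

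Let $n=3$. We keep the notation of the proof of Lemma~\ref{lem_chains}. By the computation~\eqref{eq_cycle}, $\gamma_v=\sum_uc_{[vu]}$ is a $1$-cycle in $\G$ for every vertex $v$. It is zero if $v$ is finite.

The plane $R_\eps$ has two isotropic lines $R^\pm_\eps$. We label them so that $\det_\eps(\nu^+,\nu^-)=1$ for hyperbolic pairs $\nu^\pm\in R_\eps^\pm$. Suppose that these lines carry dual norms, that is, $\|\nu^+\|\,\|\nu^-\|=1$ for such pairs. Write $\bar x_v=\bar x_v^++\bar x_v^-$, and put
$$
p_\eps(v)=\begin{cases}
\frac12\log\bigl(\|\bar x_v^+\|/\|\bar x_v^-\|\bigr)&\text{if $v$ is finite,}\\
\pm\log\|\bar x_v\|&\text{if $v$ is ideal and $\bar x_v\in R_\eps^\pm$.}
\end{cases}
$$
An edge $[uv]$ of $C_\eps$ lies on a geodesic $p\mapsto(\exp(p)\nu^++\exp(-p)\nu^-)/\sqrt2$ with $\|\nu^\pm\|=1$. Its finite or truncated ends have coordinates $p_\eps(u)$ and $p_\eps(v)$. Therefore
$$
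V_{uv}\det\nolimits_\eps(\bar x_u,\bar x_v)/s_{uv}=p_\eps(u)-p_\eps(v),
$$
and (c) gives
\begin{equation}\label{eq_three}
\sum_\sigma V_\sigma\ord\Theta_\sigma=\sum_{v\text{ ideal}}\ \sum_\eps\gamma_v(\eps)\,p_\eps(v).
\end{equation}
We shall choose the norms so that every inner sum vanishes.

The Hodge star splits $\bigwedge^2F^4$ into orthogonal $3$-dimensional spaces $E^+$ and $E^-$. Every lattice $L$ has an orthonormal basis, so $\bigwedge^2L=L^+\oplus L^-$ with lattices $L^\pm$ of $E^\pm$. Take an edge $\eps$ as in~\eqref{eq_frame}, and a hyperbolic pair $\nu^\pm\in L_0$ with $\det(\nu^+,\nu^-,e,f)=1$. With the appropriate labelling of $E^\pm$, which is the same for all edges, the vectors $e\wedge\nu^\pm$ and $f\wedge\nu^\mp$ lie in $E^\pm$. They form a frame of an edge $\eps^\pm=[L^\pm L'^\pm]$ of the tree $\G(E^\pm)$.

For adjacent lattices $A,A'$ of $E^\pm$, the complex lines $A/(A\cap A')$ and $A'/(A\cap A')$ are dual under the pairing $t\,(a,a')|_{t=0}$. Choose dual norms on them, once for each unoriented edge of the two trees. Define the norms on $R^\pm_\eps$ by
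$$
\|\bar\nu\|^2=\|e\wedge\nu\|\cdot\|t^{-1}f\wedge\nu\|,\qquad\nu=\nu^\pm .
$$
The two factors depend only on $\bar\nu$ and on the classes of $e$ and $t^{-1}f$ modulo $L\cap L'$. A change of frame multiplies these two classes by mutually inverse numbers. So the norms are well defined. They are dual because the chosen norms are.

For a nonzero $z\in E^\pm$, define a $1$-cochain $\varphi_z$ on $\G(E^\pm)$ by
$$
\varphi_z([AA'])=\begin{cases}
\log\|t^kz\|&\text{if $t^kz\in A\setminus A'$ for some $k$,}\\
-\log\|t^kz\|&\text{if $t^kz\in A'\setminus A$ for some $k$,}\\
0&\text{otherwise.}
\end{cases}
$$
At most one $k$ occurs, since $tA\subset A'$ and $tA'\subset A$.

Let $v$ be ideal. Fix a hyperbolic pair $\xi^\pm$ orthogonal to $x_v$, labelled so that $z^\pm=\xi^\pm\wedge x_v\in E^\pm$. An edge $\eps$ occurring in $\gamma_v$ lies in some $\G_{[vu]}$. So we can take $L_0=\langle x_v,x_u\rangle$ and $x_v=\nu^\pm$ for one of the two signs. After rescaling the frame by a unit, we have $e\equiv t^k\xi^\pm$ and $f\equiv t^{-k}\xi^\mp$ modulo $Fx_v$ for some $k$. Hence
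$$
2p_\eps(v)=\pm\bigl(\log\|t^kz^\pm\|+\log\|t^{-k-1}z^\mp\|\bigr)
=\varphi_{z^+}(\eps^+)-\varphi_{z^-}(\eps^-)
$$
for either sign. The images of $\gamma_v$ in the trees $\G(E^\pm)$ are $1$-cycles, so they are zero. Thus the right-hand side of~\eqref{eq_three} vanishes, and Lemma~\ref{lem_flex} applies.
\end{proof}

\section{Towards scissors congruence}

The \emph{Dehn invariant} of a pseudomanifold polyhedron with non-degenerate facets is $\sum_\sigma V_\sigma\otimes\theta_\sigma\in\R\otimes(\R/\pi\Z)$. A.\,A.~Gaifullin and L.\,S.~Ignashchenko~\cite{GI18} proved that it is constant during every flex of a bounded polyhedron in $\Lambda^n$, provided that the volume is constant during every flex of this polyhedron. Corollary~\ref{cor_bellows} removes this condition.

\begin{cor}
For every $n\ge3$, the Dehn invariant of a bounded flexible polyhedron in $\Lambda^n$ is constant.
\end{cor}

In $\R^3$ and $\R^4$ the volume and the Dehn invariant determine the scissors congruence class. No such theorem is available in $\Lambda^n$, and our argument does not answer the following question.

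\begin{quest}
Does a bounded flexible polyhedron in $\Lambda^n$, $n\ge3$, stay in one scissors congruence class?
\end{quest}

\end{document}
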